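\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\s}{\sigma}
\newcommand{\E}{\mathcal E}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\title[The sharp range for helical Ginzburg-Landau filaments]{Helical vortex filaments in the 3-dimensional Ginzburg-Landau equation: the sharp range of existence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider entire solutions of
\[
\e^2\Delta u+(1-|u|^2)u=0\quad\text{in }\R^3
\]
with the symmetries of $n$ equally spaced helices of pitch $2\pi$. D\'avila, del Pino, Medina and Rodiac found such solutions for $n$ fixed and $\e$ small depending on $n$. We prove that, for $\e$ below an absolute constant and every $n\ge2$, a solution of this kind vanishing exactly on $n$ helices exists if and only if $n\e<\ka_n$. Here $-\ka_n^2$ is an eigenvalue of the linearization at the planar vortex of degree $n$, and $\ka_n\to1$. We find the asymptotic radius of the helices uniformly for $2\le n\le(1-\eta)/\e$. Without any smallness assumption, nontrivial helical solutions exist whenever $n\e<\ka_n$. As a consequence, for $\e=1$ the Ginzburg-Landau version of the Gibbons conjecture has a counterexample of minimal period $T$ exactly when $T>2\pi$.
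\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the zero sets, or \emph{vortex filaments}, of complex-valued entire solutions of the Ginzburg-Landau equation
\begin{equation}\label{GL}
\e^2\Delta u+(1-|u|^2)u=0,\qquad (z,t)\in\C\times\R\simeq\R^3.
\end{equation}
The simplest filaments are straight. They are given by $W_n(z/\e)$, where $W_n=w(r)e^{in\theta}$ is the standard planar vortex of degree $n$, whose profile $w=w_n>0$ solves
\[
w''+\frac{w'}r-\frac{n^2}{r^2}w+(1-w^2)w=0,\qquad w(0)=0,\quad w(\infty)=1.
\]

Del Pino and Kowalczyk \cite{dPK} derived an interaction energy for nearly parallel filaments and conjectured that its helical critical points correspond to solutions of \eqref{GL}. Contreras and Jerrard \cite{CJ} justified this energy by $\Gamma$-convergence. The conjecture was proved by D\'avila, del Pino, Medina and Rodiac \cite[Theorem 1]{DDMR}. For $n\ge2$ and $\e$ small depending on $n$, they obtained a solution
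\begin{equation}\label{old}
u=\prod_{j=1}^nW_1\Big(\frac{z-Re^{it}e^{2\pi ij/n}}{\e}\Big)+O\Big(\frac1{|\log\e|}\Big),\qquad R^2=\frac{n-1+o(1)}{|\log\e|}.
\end{equation}
Their Lyapunov-Schmidt construction has been extended to traveling waves \cite{DDMR2} and to systems \cite{DGY}. In these works $n$ is fixed and the filaments collapse onto the axis. Our aim is to determine all the numbers $n$ that can occur for a given $\e$.

\begin{definition}
Let $n\ge2$. A smooth solution $u$ of \eqref{GL} is \emph{$n$-helical} if
\[
u(e^{ih}z,t+h)=e^{inh}u(z,t)\quad(h\in\R),\qquad u(e^{2\pi i/n}z,t)=u(z,t),
\]
and
\begin{equation}\label{gib}
\lim_{|z|\to\infty}|u(z,t)|=1\quad\text{uniformly in }t.
\end{equation}
It is \emph{trivial} if $u=cW_n(z/\e)$ with $|c|=1$. It \emph{has $n$ filaments of radius $R>0$} if the zeros of $u(\cdot,t)$ are exactly the points $Re^{it}e^{2\pi ij/n}$, $j=1,\dots,n$, and the Jacobian of $u(\cdot,t)$ is positive at each of them.
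\end{definition}

These are the symmetries of the product in \eqref{old}. The second variation of the planar energy at $W_n$ in a direction $a(r)+b(r)e^{2in\theta}\in H^1(\R^2)$, with $a,b$ real, is a multiple of
\[
B(a,b)=\int_0^\infty\Big(a'^2+b'^2+\frac{4n^2}{r^2}b^2+(2w^2-1)(a^2+b^2)+2w^2ab\Big)r\,dr.
\]
We define $\ka_n>0$ by
\[
-\ka_n^2=\inf\Big\{B(a,b):\ \int_0^\infty(a^2+b^2)\,r\,dr=1\Big\}.
\]
With $j_0$ the first zero of the Bessel function $J_0$, we show in the Appendix that
\begin{equation}\label{kn}
\frac n{n+3}<\ka_n<1,\qquad \lim_{n\to\infty}n^2(1-\ka_n^2)=j_0^2.
\end{equation}

\begin{theorem}\label{T1}
There is an absolute constant $\e_0>0$ such that, for all $0<\e<\e_0$ and all $n\ge2$, the following are equivalent:
\begin{itemize}
\item[(a)] $n\e<\ka_n$;
\item[(b)] equation \eqref{GL} has a nontrivial $n$-helical solution;
\item[(c)] equation \eqref{GL} has an $n$-helical solution with $n$ filaments.
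\end{itemize}
\end{theorem}

Thus $n$ can be as large as about $1/\e$. To locate the filaments, let $R_*=R_*(n,\e)\in(0,1)$ be the solution of
\begin{equation}\label{law}
R_*^2\Big(n+\frac{|\log(n\e)|}{\sqrt{1+R_*^2}}\Big)=n-1.
\end{equation}

\begin{theorem}\label{T2}
For every $\eta\in(0,1)$ there is $\e_\eta>0$ such that, for $\e<\e_\eta$ and $2\le n\le(1-\eta)/\e$, there is an $n$-helical solution with $n$ filaments of radius $R$, where $|R/R_*-1|\le\eta$.
\end{theorem}

For fixed $n$ this is the radius in \eqref{old}. If $n/|\log\e|$ has a finite positive limit, $R_*$ tends to a number in $(0,1)$, so the filaments are no longer nearly parallel. If $n\gg|\log\e|$, they accumulate on the cylinder $|z|=1$.

As observed in \cite{DDMR}, helical solutions give a negative answer to a question of Brezis modeled on the Gibbons conjecture: must a solution satisfying \eqref{gib} be independent of $t$? Our last result has no small parameter, and it identifies the periods for which the answer is negative.

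\begin{theorem}\label{T3}
Let $n\ge2$ and $\e>0$. A nontrivial $n$-helical solution exists if $n\e<\ka_n$, in particular if $\e\le1/(n+3)$, and none exists if $\e\ge1/n$. Every such solution has minimal period $2\pi/n$ in $t$, and its zero set is a nonempty union of helices that avoids the axis.

Equation \eqref{GL} with $\e=1$ has a solution satisfying \eqref{gib} and of minimal period $T>0$ in $t$ if and only if $T>2\pi$.
\end{theorem}

The constant $\e_0$ comes from a compactness argument. We have not been able to decide whether Theorem \ref{T1} also holds for $\e\ge\e_0$; by Theorem \ref{T3} this concerns only finitely many $n$. We do not prove uniqueness, nor the error bound in \eqref{old} for our solutions.

The solutions are minimizers of a renormalized energy with nonnegative integrand (Section \ref{s3}). Minimization was used earlier by Chiron \cite{Ch} for a single traveling helix. Necessity of (a) concerns all solutions, not only minimizers, and is proved in Section \ref{s4} with the help of Mironescu's division by $w$ \cite{M96}. To count the zeros we treat three limits of $n\e$ separately. If $n\e\to0$, each filament has a standard vortex core. If $n\e$ tends to a number in $(0,1)$, the cores merge into a periodic row. If $n\e\to1$, we see an interface between two Fourier modes, which we control by a rearrangement of the Fourier coefficients. A planar relative of our threshold is the bifurcation of solitonic vortices in a strip \cite{AS,AGS}.

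\section{The 2-dimensional problem and first estimates}\label{s2}

Let $\ka=n\e$ and $\mu=1-\ka^2$. The two symmetries in the definition mean that
\[
u(\e re^{i\theta},t)=e^{int}V(r,\s),\qquad \s=n(\theta-t)\in\R/2\pi\mathbb Z.
\]
With $\Delta=\partial_r^2+r^{-1}\partial_r$, $D=\partial_\s-i$ and $N(V)=|V|^2V$, equation \eqref{GL} becomes
\begin{equation}\label{V}
\Delta V=AV-V+N(V),\qquad A=-\frac{n^2}{r^2}\partial_\s^2-\ka^2D^2.
\end{equation}
For $\ka=0$ this is the equation on a cone studied in \cite{CLWY}. The operator $A$ multiplies $e^{ik\s}$ by
\[
q_k=\frac{n^2k^2}{r^2}+\ka^2(k-1)^2.
\]
We write $\av\cdot$ for the mean in $\s$, $\|X\|^2=\av{|X|^2}$, and $X\cdot X'=\operatorname{Re}(\overline XX')$. An integral of a function of $r$ written without a differential is taken over $(0,\infty)$ with respect to $r\,dr$. Constants $C,c>0$ are independent of $n$ and $\e$. We omit the indices of sequences and pass to subsequences freely. Set
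\[
V=\sum_ka_k(r)e^{ik\s},\qquad a=a_0,\quad f=a_1,\quad \psi=V-fe^{i\s},\quad s=\|\psi\|,\quad \varrho_o^2=\sum_{k\text{ odd},\,k\ne1}|a_k|^2.
\]

With $\phi=e^{-i\s}\psi$, the mode $k=1$ of \eqref{V} is
\begin{equation}\label{f}
\Delta f-\frac{n^2}{r^2}f+(1-|f|^2)f=G:=s^2f+2\av{(f\cdot\phi)\phi}+\av{N(\phi)}.
\end{equation}
The last term vanishes if $\phi$ has only odd modes, and the even modes of $\phi$ have norm $\varrho_o$. Hence
\begin{equation}\label{T}
|\av{N(\phi)}|\le Cs\varrho_o\sup_\s|\psi|.
\end{equation}
By \eqref{V}, $r\av{iV\cdot V_r}$ is constant, hence zero. So where $f=|f|e^{i\vartheta}\neq0$,
\begin{equation}\label{flux}
|f|^2\vartheta'=-\av{i\psi\cdot\psi_r}.
\end{equation}
For an $n$-helical solution the maximum principle gives $|u|\le1$. Therefore each derivative of $u(\e\,\cdot)$ is bounded by an absolute constant.

The next estimate on the oscillation is in the spirit of \cite{CHS}.

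\begin{lemma}\label{osc}
An $n$-helical solution satisfies
\begin{equation}\label{s}
\tfrac12\Delta s^2\ge\|\psi_r\|^2+\big(\tfrac12|f|^2+\tfrac12s^2-\mu\big)s^2,\qquad \Delta s\ge\big(\tfrac12|f|^2-\mu\big)s,
\end{equation}
as well as $s^2\le2\mu_+$ and $\|V-a\|\le\sqrt2\,w$. For some $|c_0|=1$, the function $V-c_0we^{i\s}$ and its first derivatives decay exponentially as $r\to\infty$. If $\frac12\le\ka\le1$, then
\begin{equation}\label{sup}
|\psi(r,\s)|+|\psi_r(r,\s)|\le C\sup_{|r'-r|\le1}s(r').
\end{equation}
\end{lemma}

\begin{proof}
We use the elementary inequality
\begin{equation}\label{mon}
(N(v)-N(v'))\cdot(v-v')\ge\tfrac12(|v|^2+|v'|^2)|v-v'|^2.
\end{equation}
Apply it to the values of $e^{-ij\s}V$ at two angles and average in both. For $X=V-a_je^{ij\s}$ we get
\begin{equation}\label{mon2}
\av{N(V)\cdot X}\ge\tfrac12\av{|V|^2(|X|^2+\|X\|^2)}.
\end{equation}
Take $j=1$. Since $q_k\ge\ka^2$ for $k\ne1$ and $|s'|\le\|\psi_r\|$, we obtain \eqref{s}, the second inequality in the weak sense. For large $r$ we have $|V|\to1$, and \eqref{mon2} gives $\Delta s^2\ge\ka^2s^2$. So $s$ decays exponentially, and by interpolation so do the derivatives of $\psi$. At a maximum point of $s$, \eqref{s} gives $s^2\le2\mu_+$.

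By \eqref{f} and \eqref{flux}, $h=1-|f|/w$ tends to zero and
\[
-h''-\Big(\frac1r+\frac{2w'}w\Big)h'+|f|(w+|f|)h
\]
is exponentially small, as is $\vartheta'$. The maximum principle gives the stated decay.

Taking $j=0$, we find that $g=\|V-a\|/\sqrt2$ satisfies $\Delta g\ge(n^2/r^2+g^2-1)g$. The rotational symmetry gives $g=O(r^n)$ at $0$. So $g\le w$ by Lemma \ref{Lw}(iii).

Finally, let $\Psi$ be the difference between $u(\e\,\cdot)$ and its mean in $t$. Then $|\Psi|=|\psi|$ and $|\Delta_{\R^3}\Psi|\le C(|\Psi|+s)$. Interior estimates on unit balls give \eqref{sup}.
\end{proof}

We also need helical versions of the identities of Brezis, Merle and Rivi\`ere \cite{BMR} and of Mironescu \cite{M96}.

\begin{lemma}\label{poh}
For an $n$-helical solution let $U=V/w$ and
\[
\mathcal P(r)=\av{r^2|U_r|^2+n^2(|U|^2-|U_\s|^2)-\ka^2r^2|DU|^2-\tfrac12r^2w^2(1-|U|^2)^2}.
\]
Then
\begin{gather}
\int\av{\ka^2|DV|^2+\tfrac12(1-|V|^2)^2}=\frac{n^2}2,\label{P1}\\
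\mathcal P(r_0)=\int_{r_0}^\infty\Big\langle4r^2\frac{w'}w|U_r|^2+2\ka^2r|DU|^2+\tfrac12(r^2w^2)'(1-|U|^2)^2\Big\rangle dr.\label{P2}
\end{gather}
If $u$ vanishes at a point of the axis, then it is trivial.
\end{lemma}

\begin{proof}
For \eqref{P1}, multiply \eqref{V} by $r^2V_r$ and integrate in $dr\,d\s$. For \eqref{P2}, multiply the equation
\[
\Delta U+\frac{2w'}wU_r+\frac{n^2}{r^2}(U_{\s\s}+U)+\ka^2D^2U+w^2(1-|U|^2)U=0
\]
by $r^2U_r$. The terms at infinity are given by Lemma \ref{osc}.

If $u$ vanishes at a point of the axis, it vanishes on all of it. By \eqref{GL}, the lowest order term in its Taylor expansion in $z$ is harmonic. By symmetry its degree is a positive multiple of $n$. So $U\to c_1e^{i\s}+c_2e^{-i\s}$ in $C^1$ and $rU_r\to0$ as $r\to0$. Hence $\mathcal P(0^+)=0$, and \eqref{P2} gives $U_r=DU=0$ and $|U|=1$.
\end{proof}

\section{Variational formulation of the problem}\label{s3}

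Let $\ka<1$, $q=\min_kq_k=\min(\ka^2,n^2/r^2)$ and $m=\sqrt{1-q}$. We define
\[
\E(V)=\int\Big(\|V_r\|^2+\sum_k(q_k-q)|a_k|^2+\tfrac12\av{(m^2-|V|^2)^2}\Big).
\]
The integrand is nonnegative. It equals
\begin{equation}\label{dens}
\Big\langle|V_r|^2+\frac{n^2}{r^2}|V_\s|^2+\ka^2|DV|^2+\tfrac12(1-|V|^2)^2\Big\rangle-\Big(q-\frac{q^2}2\Big),
\end{equation}
which is the Ginzburg-Landau energy density minus a fixed function. Let $\mathcal H$ be the set of $H^1_{\rm loc}$ maps with $\E<\infty$. Let $\mathcal H_\R$ be the subset of those whose coefficients $a_k$ are all real.

\begin{proposition}\label{ex}
The functional $\E$ attains its minimum on $\mathcal H$ and on $\mathcal H_\R$. The minimizers define $n$-helical solutions, which are nontrivial if $\ka<\ka_n$.
\end{proposition}

\begin{proof}
Both sets contain $we^{i\s}$. A minimizing sequence of maps $u$ is bounded in $H^1\cap L^4$ on bounded sets. The integral over each interval $(0,r_0)$ is weakly lower semicontinuous and the integrand is nonnegative, so a weak limit is a minimizer. Truncation in \eqref{dens} shows that $|V|\le1$. In $\mathcal H_\R$ both sides of \eqref{V} have real coefficients, so \eqref{V} holds in both cases. The axis has zero capacity, so $u$ is a smooth solution of \eqref{GL}. Since $\nabla u$ is bounded and $m^2-|u|^2$ is square integrable on a horizontal plane, \eqref{gib} holds.

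The quadratic part of $\E$ at $we^{i\s}$ is
\[
\mathcal Q(X)=\int\av{|X_r|^2+AX\cdot X-(1-w^2)|X|^2+2w^2(e^{i\s}\cdot X)^2}.
\]
For real $a,b$ we have $\mathcal Q(a+be^{2i\s})=B(a,b)+\ka^2\int(a^2+b^2)$. This takes negative values if $\ka<\ka_n$, and then the trivial solutions are not minimizers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Existence follows from Proposition \ref{ex} and \eqref{kn}. By Lemma \ref{poh}, a nontrivial solution has $u(0,t)=a(0)e^{int}\ne0$. So its minimal period is $2\pi/n$, and $0<s(0)^2\le2\mu_+$ gives $\ka<1$. The degree of $V(r,\cdot)$ is $0$ for small $r$ and $1$ for large $r$. Hence $V$ has zeros, and each of them gives $n$ helices.

If $T>2\pi$, take $\ka=2\pi/T$, choose $n$ with $\ka_n>\ka$, and rescale. Conversely, let $u$ have period $T\le2\pi$, and let $s(z)^2$ be the variance of $u(z,\cdot)$. The proof of \eqref{s} gives $\Delta_zs^2\ge s^4$ in $\R^2$. A bounded subharmonic function in the plane is constant, so $s=0$.
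\end{proof}

\section{Non-existence beyond the threshold}\label{s4}

\begin{proposition}\label{non}
If $n$ is sufficiently large and $\ka\ge\ka_n$, every $n$-helical solution is trivial.
\end{proposition}

\begin{proof}
Otherwise there are nontrivial solutions with $n\to\infty$ and $\ka_n\le\ka<1$. By \eqref{kn}, $\mu\le Cn^{-2}$. Let $S=\max s$. By Lemmas \ref{osc} and \ref{poh},
\[
0<S\le C/n,\qquad |\psi|+|\psi_r|\le CS.
\]

\noindent\emph{Step 1: integral bounds.} Integrating \eqref{s} gives $\int(\|\psi_r\|^2+\frac12|f|^2s^2)\le\mu\int s^2$. Where $|f|\le\frac12$ we have $|V|\le\frac34$, so by \eqref{P1} this set has measure at most $Cn^2$. Thus $\int s^2\le Cn^2S^2+8\mu\int s^2$. Also, $\Delta s+\mu s\ge0$ in $\R^2$, so the mean value inequality applies on the disc of radius $n$ about a maximum point of $s$. Altogether,
\begin{equation}\label{int}
\int s^2\le Cn^2S^2,\qquad\int\big(\|\psi_r\|^2+|f|^2s^2\big)\le CS^2,\qquad\int s^4\ge cn^2S^4.
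\end{equation}

\noindent\emph{Step 2: $y=f/w$ satisfies $|y|\to1$ uniformly.} Since $|f|,\varrho_o\le\sqrt2\,w$, we get from \eqref{f} and \eqref{T}
\begin{equation}\label{y}
y''+\frac{1+2P}ry'+w^2(1-|y|^2)y=g,\qquad |g|\le CSs,
\end{equation}
where $P=rw'/w$. Multiply by $y'$ and integrate in $dr$. As $y'(0)=0$, Young's inequality gives
\begin{equation}\label{y2}
\int_0^\infty\Big(\frac{1+4P}r|y'|^2+ww'(1-|y|^2)^2\Big)dr\le\int|g|^2\le Cn^2S^4\le\frac C{n^2}.
\end{equation}
The functions $x\mapsto y(nx)$ are therefore bounded in $H^1(0,3)$ and converge uniformly to some $y_\infty$. By Lemma \ref{Lw}(ii) and the second term in \eqref{y2}, $|y_\infty|=1$ on $[1,3]$. By Lemma \ref{Lw}(i) and the first term, $y_\infty$ is constant on $[0,1]$.

By \eqref{y2} there is $r_0\in[2n,3n]$ with $|y'(r_0)|\le C/n$. As $w(r_0)\ge\frac12$,
\[
\mathcal P(r_0)\le r_0^2\|U_r\|^2+n^2|a|^2/w^2\le C.
\]
Then \eqref{P2} gives $\int_{r_0}^\infty\av{(1-|U|^2)^2}dr\le C/n$. The integrand is uniformly Lipschitz, so it tends to zero uniformly. Hence $|y|\to1$ on $[3n,\infty)$ as well.

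\smallskip
\noindent\emph{Step 3: phase and modulus of $f$.} Multiplying \eqref{y} by $irw^2y$, and using also \eqref{flux}, we get
\[
|\vartheta'(r)|\le\frac{CS^2}{w(r)^2}\min\Big\{1,\ \frac1r\int_0^rw(r')^2r'dr'\Big\}.
\]
Fix a small $\eta>0$. For $r\ge(1+\eta)n$ and $n$ large, $w^2\ge\eta$. For $r\le(1+\eta)n$ we split the integral at $(1-\eta)n$, below which $P\ge n\sqrt\eta$. This bounds it by $rw(r)^2(2\eta n+\eta^{-1/2})$. As $\eta$ is arbitrary,
\begin{equation}\label{th}
\sup|\vartheta'|=o(n)S^2.
\end{equation}
In particular $\vartheta'^2\le CS^2$, so $\Delta|f|=(n^2/r^2+|f|^2-1+O(S^2))|f|$. By Lemma \ref{Lw}(iii), $|f|$ lies between the two functions $\lambda w(\lambda r)$ with $\lambda=1\pm CS^2$. Since $0<P<n$,
\begin{equation}\label{mod}
\big||f|^2-w^2\big|\le CnS^2|f|^2.
\end{equation}

\noindent\emph{Step 4: conclusion.} Let $X=e^{-i\vartheta}\psi$. In $\mathcal Q(X)$ the modes $k=0,2$ decouple from the others. Their real and imaginary parts contribute two terms of the form $B(a,b)+\ka^2\int(a^2+b^2)$, which are nonnegative because $\ka\ge\ka_n$. For the remaining modes $q_k\ge n^2/r^2+4\ka^2$. Moreover $-\Delta+n^2/r^2+w^2-1\ge0$, since this operator annihilates $w>0$. Hence $\mathcal Q(X)\ge\int\varrho_o^2$.

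Now test \eqref{V} with $\psi$. Since
\[
\av{N(V)\cdot\psi}=|f|^2s^2+2|f|^2\av{(e^{i\s}\cdot X)^2}+3f\cdot\av{N(\phi)}+\av{|\psi|^4},
\]
we obtain
\[
\mathcal Q(X)+\int s^4\le\int\Big(2|\vartheta'|s\|\psi_r\|+\vartheta'^2s^2+3\big||f|^2-w^2\big|s^2+CS|f|s\varrho_o\Big).
\]
By \eqref{int} and \eqref{th}, the first two terms contribute $o(n^2S^4)$. By \eqref{mod}, the third contributes $O(nS^4)$. The last contributes at most $\int\varrho_o^2+CS^4$. So $\int s^4=o(n^2S^4)$, contradicting \eqref{int}.
\end{proof}

\section{The vortex set when $n\e$ stays away from 1}\label{s5}

If $V$ has a single zero and it is nondegenerate, then its degree is $+1$. After a translation in $\s$, the solution $u$ then has $n$ filaments. Their radius is the value of $x:=\e r$ at the zero.

\subsection{Another form of the energy}
Set
\[
\omega=\sqrt{1+x^2},\qquad\alpha=\frac{x^2}{\omega^2},\qquad\delta=\Big(\frac{n^2}{r^2}+\ka^2\Big)^{1/2}=\frac{\ka\omega}x,\qquad d\tau=\delta\,dr=\frac{n\omega}x\,dx.
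\]
We use $(\tau,\s)$ as coordinates on a flat cylinder, and call the circles $\tau=\text{const}$ \emph{slices}. The $\tau$-derivatives of $\alpha$, $\log\omega$ and $\log\delta$ are $O(1/n)$. We have $E:=\E/n=\int_\R\omega F\,d\tau$, where
\[
F=\|V_\tau\|^2+\sum_k\big(k^2-2\alpha k+(2\alpha-1)_+\big)|a_k|^2+\frac1{2\delta^2}\av{(m^2-|V|^2)^2}\ge0.
\]

\begin{lemma}\label{axis}
Consider a sequence of minimizers in $\mathcal H$ or $\mathcal H_\R$, with $\ka$ bounded away from $1$. Suppose that $nF(\tau_1)\to0$ on slices where $\ka/4\le x\le1/2$. Then $|V|-m\to0$ uniformly on $\{\tau\le\tau_1\}$.
\end{lemma}

\begin{proof}
For $x\le\frac12$, $m$ is constant and $F$ is comparable to $\av{|\nabla V|^2+\delta^{-2}(m^2-|V|^2)^2}$. Also $\delta(\tau_1)\le5$. So $V(\tau_1,\cdot)$ is uniformly close to a constant of modulus $m$, and has a periodic phase. Extend it to $\tau<\tau_1$ as follows. Interpolate the modulus linearly to $m$ across a layer of width $\delta(\tau_1)$, then the phase to its mean across a layer of width $1$, and continue by a constant. This costs at most $CF(\tau_1)$. By minimality,
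\[
\int_0^{r_1}\av{(m^2-|V|^2)^2}r\,dr\le CnF(\tau_1)\to0,
\]
where $r_1\ge\frac12$ is the radius of the slice. This is an integral over a horizontal disc, so the gradient bound for $u(\e\,\cdot)$ gives the result.
\end{proof}

\subsection{Separated cores}
Here we consider minimizers in $\mathcal H$ along a sequence with $\ka\to0$ and arbitrary $n\ge2$.

\begin{proposition}\label{I}
Eventually $V$ has a single zero, which is nondegenerate. Its radius $R$ satisfies $R/R_*\to1$.
\end{proposition}

Let $\Lambda=|\log\ka|$ and
\[
\Gamma(R)=n\Big(\frac{R^2-1}2-\log R\Big),\qquad\Phi(R)=\Gamma(R)+\Lambda\sqrt{1+R^2}+\log R.
\]
For $R\le1$ we have $\Gamma(R)=\int_{R<x<1}\omega(1-2\alpha)d\tau$. The other two terms of $\Phi$ equal $\omega\log(1/\delta)+O(R)$ at $x=R$. Equation \eqref{law} says that $\Phi'(R_*)=0$. Its left side divided by $R_*$ is increasing in $R_*$, and therefore
\begin{equation}\label{Phi}
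\Phi(\lambda R_*)-\Phi(R_*)\ge(n-1)(\lambda-1-\log\lambda)\qquad(\lambda>0).
\end{equation}
In particular $\Phi(R_*)\le\Phi(1)=\sqrt2\Lambda$. Note also that $R_*^2\ge1/(2+\Lambda)$.

For a subset $\Omega$ of the cylinder let $I(\Omega)=\frac1{2\pi}\int_\Omega\mathfrak e\,d\tau d\s$, where
\[
\mathfrak e=\omega\Big(|\nabla V|^2-2\alpha\,iV\cdot V_\s+\alpha|V|^2+\frac{(1-|V|^2)^2-2q+q^2}{2\delta^2}\Big).
\]
By \eqref{dens}, $\av{\mathfrak e}=\omega F$ and $\mathfrak e\ge-1$. So if $\Omega$ lies in a union of slices of bounded total length, these slices carry energy at least $I(\Omega)-C$. At distance $\rho\le1$ from a point $p$, any map with $|V|\le1$ satisfies
\begin{equation}\label{freeze}
\Big|\frac{\mathfrak e}{\omega_p}-g_p\Big|\le C\rho\,g_p+\frac C\rho,\qquad g_p=|\nabla V|^2+\frac{(1-|V|^2)^2}{2\delta_p^2}.
\end{equation}
We use the core constant of \cite{BBH},
\[
\gamma=\lim_{L\to\infty}\Big(\frac1{2\pi}\int_{B_L}\big(|\nabla W_1|^2+\tfrac12(1-|W_1|^2)^2\big)dz-\log L\Big).
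\]
We also use the following theorem \cite{M96,San,Sha}. A map $\R^2\to\C$ that minimizes the Ginzburg-Landau energy under compactly supported perturbations is either a constant of modulus one or, up to translation, phase and conjugation, the vortex $W_1$.

\begin{lemma}\label{core}
Let $p$ be points with $\delta_p\to0$ and $\limsup|V(p)|<1$. Then $V(p+\delta_p\,\cdot)$ converges in $C^2_{\rm loc}$, along a subsequence, to a standard vortex of degree $\pm1$. There is an absolute $\rho_0\in(0,1)$ such that, if $V(p)=0$ and $\delta_p\ll\rho'\le\rho\le\rho_0$, then
\[
I(B_\rho(p))\ge\omega_p\Big(\log\frac\rho{\delta_p}+\gamma-C\rho-o(1)\Big),\qquad I(B_\rho(p)\setminus B_{\rho'}(p))\ge\omega_p\Big(\log\frac\rho{\rho'}-C\Big).
\]
\end{lemma}

\begin{proof}
The first claim follows from elliptic estimates, \eqref{freeze} and the theorem just quoted. For the second we estimate the energy on circles, as in \cite{J}. We claim that
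\begin{equation}\label{circ}
h(\rho):=\rho\int_{\partial B_\rho(p)}g_p\ge2\pi-C\frac{\delta_p}\rho\qquad\text{for }L_0\delta_p\le\rho\le\rho_0,
\end{equation}
where $L_0$ is a large absolute constant. We may assume $h(\rho)\le2\pi$. In the angular variable $\theta$ of the circle, $\|V_\theta\|_{L^2}\le C$ and $\|1-|V|\|_{L^2}\le C\delta_p/\rho$. So $|V|\ge\frac12$ there.

Suppose the degree on the circle is zero. Correcting the modulus in a layer of width $\delta_p$ and extending the phase harmonically gives a competitor of bounded energy. By \eqref{freeze} and minimality, $\int_{B_\rho}g_p\le C$. This contradicts $\int_{B_{L_0\delta_p}}g_p\ge2\pi\log L_0-C$. So the phase $\varphi$ has nonzero degree, and
\[
2\pi\le\int_0^{2\pi}\big(|V_\theta|+(1-|V|)|\varphi_\theta|\big)d\theta\le\sqrt{2\pi h(\rho)}+C\delta_p/\rho.
\]
This proves \eqref{circ}. Integrate it using \eqref{freeze}, use the convergence to the vortex on $B_{L\delta_p}$, and let $L\to\infty$.
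\end{proof}

\begin{proof}[Proof of Proposition \ref{I}]
\emph{Step 1: upper bound.} Let $p_*=(\tau_*,0)$ lie at $x=R_*$, and let $Z=e^{\tau-\tau_*+i\s}$. We use the competitor
\begin{equation}\label{test}
m\,\chi\Big(\frac{|Z-1|}{\delta_{p_*}}\Big)\frac{Z-1}{|Z-1|},\qquad\chi=\min\{1,w_1/w_1(L)\}.
\end{equation}
By \eqref{freeze}, for fixed $\rho\le\rho_0$ it satisfies
\[
I(B_\rho(p_*))\le\omega_{p_*}\big(\log(\rho/\delta_{p_*})+\gamma+C\rho+\epsilon_L+o(1)\big),
\]
where $\epsilon_L\to0$ as $L\to\infty$. The rest of $\{|\tau-\tau_*|\le1\}$ contributes a bounded amount. On the other slices,
\[
F\le m_\tau^2+(1-2\alpha)_+\mathbf 1_{\tau>\tau_*}+Ce^{-2|\tau-\tau_*|}.
\]
Here $\omega\le C+|\tau-\tau_*|$ and $\int_\R\omega m_\tau^2d\tau=O(\ka^4/n)$. Hence $E\le\Phi(R_*)+C\le\sqrt2\Lambda+C$.

\smallskip
\noindent\emph{Step 2: the outermost zero.} On a slice with $x\le1$ and $\delta$ small, where $V$ has no zero and has degree one,
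\begin{equation}\label{slice}
F\ge(1-C\delta)(1-2\alpha).
\end{equation}
Indeed, we may assume $F\le1$. Then $\sum k|a_k|^2=\av{|V|^2\varphi_\s}=1+O(\delta)$, and $k^2-2\alpha k\ge(1-2\alpha)k$.

Let $p$ be a zero with largest radius $R$. If $R\le\ka^{3/4}$, then \eqref{slice} gives $E\ge(1-o(1))\Gamma(\ka^{3/4})\ge(\frac32-o(1))\Lambda$, contradicting Step 1. So $\delta_p\le2\ka^{1/4}$.

Let $R_1=\min(R,1)$. The slices $|\tau-\tau_p|\le1$ carry at least $\omega_p(\log(1/\delta_p)-C)$. By Step 1 this forces $R\le1+o(1)$. The slices $\tau>\tau_p+1$ carry at least $(1-C\ka^{1/4})\Gamma(R_1)-C$. Thus $\Gamma(R_1)=O(\Lambda)$, and the two families together carry at least $\Phi(R_1)-C$. Consequently
\begin{equation}\label{exh}
\Phi(R_1)\le\Phi(R_*)+C,\qquad\int_{-\infty}^{\tau_p-1}F\,d\tau\le C.
\end{equation}
By \eqref{Phi}, $R$ is comparable to $R_*$, and $R/R_*\to1$ if $n\to\infty$.

\smallskip
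\noindent\emph{Step 3: there is no other zero.} The region $\ka^{1/2}<x<\ka^{1/4}$ has length at least $n\Lambda/4$. By \eqref{exh}, it contains a slice to which Lemma \ref{axis} applies. So any other zero $p'$ has $\delta_{p'}\to0$. By Lemma \ref{core}, both zeros are nondegenerate and their distance $d$ is much larger than $\delta_p$ and $\delta_{p'}$.

The ball $B'$ of radius $\frac12\min(d,\rho_0)$ about $p'$ has $I(B')\to\infty$. It lies in $\{\tau<\tau_p+1\}$ and in the annulus $d/2\le|\cdot-p|\le3d/2$. Removing this annulus from $B_{\rho_0}(p)$ changes the lower bound of Lemma \ref{core} by a bounded amount. Hence $E\ge\Phi(R_1)-C+I(B')$, contradicting Step 1.

\smallskip
\noindent\emph{Step 4: the radius when $n$ is fixed.} Now $R\to0$. Fix $\rho$ small and $T$ large. Split the cylinder into
\[
B_\rho(p),\qquad\Omega=\{\tau<\tau_p+T\}\setminus B_\rho(p),\qquad\Omega'=\{\tau>\tau_p+T\}.
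\]
By Lemmas \ref{axis} and \ref{core} and Step 3, $|V|\to1$ uniformly on $\Omega$. There $\mathfrak e\ge(1-\alpha)|\nabla V|^2-\omega\alpha$, and $\alpha\to0$ uniformly and in $L^1(\Omega)$. Use the conformal coordinate $Z$, now normalized by $Z(p)=1$. On the circles $|Z-1|=\text{const}\in(\rho+C\rho^2,e^T-1)$ the map $V$ has degree one. Together with \eqref{slice}, this gives
\[
I(\Omega)\ge T-\log\rho-C(\rho+e^{-T})-o(1),\qquad I(\Omega')\ge\Gamma(R)-T-o(1).
\]
Add the bound of Lemma \ref{core}, and let $\rho\to0$ and $T\to\infty$. We get $E\ge\Phi(R)+\gamma-o(1)$. The map \eqref{test} attains these three bounds, with $p_*$ in place of $p$, up to errors $C(\rho+e^{-T})+\epsilon_L+o(1)$. So $E\le\Phi(R_*)+\gamma+o(1)$, and \eqref{Phi} gives $R/R_*\to1$.
\end{proof}

\subsection{A row of vortices}
For $V\in\mathcal H_\R$ we write
\[
Y=Y_1+iY_2=e^{-i\s/2}V.
\]
Then $Y_1$ is even about $\s=0$ and odd about $\s=\pi$, and $Y_2$ has the opposite parities. Any pair on $0\le\s\le\pi$ with $Y_2=0$ at $\s=0$ and $Y_1=0$ at $\s=\pi$ extends in this way. With $\beta=n^2/r^2-\ka^2$, an integration by parts gives
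\begin{equation}\label{AY}
\av{AV\cdot V}=\delta^2\av{|Y_\s|^2+\tfrac14|Y|^2}-2\beta\av{Y_2\,\partial_\s Y_1}.
\end{equation}

\begin{proposition}\label{II}
Consider minimizers in $\mathcal H_\R$ with $n\to\infty$ and $\ka\to\bar\ka\in(0,1)$. Eventually $V$ has a single zero, which is nondegenerate, and its radius tends to $1$.
\end{proposition}

\begin{proof}
Constants may now depend on $\bar\ka$. Let $\bar m^2=1-\bar\ka^2$, and let $\bar F$ be $F$ with its coefficients frozen at $x=1$, $\ka=\bar\ka$. Let $\bar c$ be the infimum of $\int_\R\bar Fd\tau$ over maps with real coefficients that equal one of $\pm\bar m$ for $\tau\ll0$ and one of $\pm\bar me^{i\s}$ for $\tau\gg0$. Placing such a map at $x=1$ and multiplying it by $m/\bar m$ gives $E\le\sqrt2\,\bar c+o(1)$.

\smallskip
\noindent\emph{Step 1: reduction to a limit problem.} The derivatives of $V$ in $(\tau,\s)$ are bounded, so $F$ is uniformly Lipschitz. For $x\ge\frac14$,
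\[
F\ge\tfrac12\sum_kk(k-1)a_k^2+c\av{(m^2-|V|^2)^2}.
\]
So a slice with $x\ge\frac14$ and small $F$ is $H^1$-close to $\pm m$ (type 0) or to $\pm me^{i\s}$ (type 1). For type 0 we have $F\ge c(2\alpha-1)$, and for type 1 we have $F\ge c(1-2\alpha)$.

The slices of neither type are covered by boundedly many unit intervals. Group these into clusters of bounded length at diverging mutual distances. Between clusters the type is constant. It is 0 for most slices in $\frac14<x<\frac12$, and 1 near infinity. Hence some cluster has type 0 on its left and type 1 on its right, over lengths tending to infinity. As $E$ is bounded, $\alpha\to\frac12$ there, that is, $x\to1$.

The translates of $V$ centered at this cluster converge in $C^2_{\rm loc}$ to a map $\bar V$ with $\int_\R\bar Fd\tau\le\bar c$. Using the symmetries $V\mapsto-V$ and $\s\mapsto\s+\pi$, we may assume that $\bar V$ tends in $C^1$ to $\bar m$ at $-\infty$ and to $\bar me^{i\s}$ at $+\infty$. By a cut-off, any map with these limits has energy at least $\bar c$. So $\bar V$ is a minimizer, and it accounts for all of $E$ in the limit.

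Consequently, at large distance from the cluster $F$ is small, and there are no zeros with $x\ge\frac14$. Also $\int_{1/4<x<1/2}Fd\tau\to0$ over a length at least $n\log2$, so Lemma \ref{axis} excludes zeros with $x\le\frac14$. It remains to show that $\bar V$ has a single, nondegenerate zero.

\smallskip
\noindent\emph{Step 2: the zeros of $\bar V$.} We reflect on nodal domains, following Bauman, Carlson and Phillips \cite{BCP}. Let $Y$ correspond to $\bar V$. At $x=1$ we have $\beta=0$. So by \eqref{AY} the frozen energy is even in each $Y_j$, and each $Y_j$ solves a linear Schr\"odinger equation.

The pair $(|Y_1|,Y_2)$ on $0\le\s\le\pi$ is also a minimizer. By the strong maximum principle and Hopf's lemma, $Y_1>0$ for $0\le\s<\pi$ and $\partial_\s Y_1<0$ at $\s=\pi$. Thus the zeros of $\bar V$ are those of $Y_2(\cdot,\pi)$.

On the strip $0<\s<2\pi$, the function $Y_2$ is negative for $\tau\ll0$ and positive for $\tau\gg0$. It has no bounded nodal domain. Otherwise we could change its sign on that domain and its mirror image, obtaining a different analytic minimizer that agrees with $\bar V$ on an open set. So $\{Y_2>0\}$ and $\{Y_2<0\}$ are connected.

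At a critical zero of $Y_2$, at least four sectors of alternating sign would meet. A curve in $\{Y_2>0\}$ joining two positive sectors would then enclose a negative one, which is impossible. Since $\partial_\s Y_2(\cdot,\pi)=0$, the zeros of $Y_2(\cdot,\pi)$ are simple.

Finally, suppose $Y_2(\tau_1,\pi)>0>Y_2(\tau_2,\pi)$ with $\tau_1<\tau_2$. A path in $\{Y_2>0\}$ from $(\tau_1,\pi)$ to $+\infty$, together with its mirror image, would separate $(\tau_2,\pi)$ from $-\infty$. This is impossible too, so there is exactly one zero.
\end{proof}

\section{The vortex set when $n\e$ is close to 1}\label{s6}

In this section $\ka<\ka_n$ and $\ka\to1$, so that $n\to\infty$. By Lemma \ref{osc}, $|\psi|\le C\sqrt\mu$. Near the threshold, $V$ may be extremely small in a large region around its zero. We therefore need estimates relative to the size of $a$ and $f$.

\subsection{Two dominant modes}
Let $V_e$ and $V_o$ be the sums of the even and of the odd modes of $V$. Let $\varrho_e=\|V_e-a\|$ and $\zeta=V-a-fe^{i\s}$.

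\begin{lemma}\label{dom}
For $\ka$ close to $1$ there is a minimizer in $\mathcal H_\R$ such that $a>0$, $f\ge\lambda w(\lambda\,\cdot)$ with $\lambda=1-C\mu$, and
\begin{gather}
\Delta a=\big(-\mu+O(\sup_\s|V|^2)\big)a,\qquad\Delta f=\big(\beta+f^2+O(\mu)\big)f,\label{af}\\
|\zeta|+|\zeta_\tau|+|\zeta_\s|+|\zeta_{\s\s}|\le C\sqrt\mu\,f.\label{z}
\end{gather}
In particular $\partial_\s Y_1<0$ for $r>0$ and $0<\s\le\pi$.
\end{lemma}

\begin{proof}
\emph{Step 1: a rearrangement.} Let $(X,X',\mathbf e)$ be $(V_o,V_e,e^{i\s})$ or $(V_e,V_o,1)$. By parity, the terms of $\E$ on a slice that involve $X$, other than $\|X_r\|^2$ and a multiple of $\|X\|^2$, are
\[
H(X)+\tfrac12\av{|X|^4},\qquad H(X)=\av{AX\cdot X+|X'|^2|X|^2+2(X'\cdot X)^2}.
\]
Write $X=b\,\mathbf e+\varrho\nu$ with $b\in\R$, $\varrho\ge0$, and $\nu$ a unit vector orthogonal to $\mathbf e$. Define
\[
\tilde X=\operatorname{sgn}(b)X\quad\text{if }\varrho\le|b|,\qquad\tilde X=\varrho\,\mathbf e+b\nu\quad\text{if }\varrho\ge|b|.
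\]
This map is continuous and preserves $\|X\|$. It is 1-Lipschitz, since $\|dX\|^2=db^2+d\varrho^2+\varrho^2\|d\nu\|^2$. Hence it does not increase $\|X_r\|$. If $\varrho\ge|b|$, then $|X|^2-|\tilde X|^2=(\varrho^2-b^2)(|\nu|^2-1)$, and the cross terms in $H$ cancel in the same way. So $H+\frac12\av{|\cdot|^4}$ decreases by at least
\begin{equation}\label{gain}
(\varrho^2-b^2)\big(H(\nu)-H(\mathbf e)-2\varrho^2\big).
\end{equation}

For $X=V_o$ the last factor is at least $4\ka^2-3s^2>0$. So there is a minimizer with $f\ge\varrho_o$. By \eqref{T}, $|G|\le C\mu f$. This gives the equation for $f$ in \eqref{af}, and Lemma \ref{Lw}(iii) gives the lower bound for $f$. In particular $f\ge\frac12$ for $r\ge2n$, and there \eqref{s} yields $s\le\sqrt{2\mu}\,e^{-(r-2n)/3}$. By \eqref{sup}, $|\psi|\le C\sqrt\mu\,n^2/r^2$ for all $r$.

Next take $X=V_e$, so that $X'=fe^{i\s}+O(\sup_\s|\psi|)$. Let $\nu_2$ be the coefficient of $e^{2i\s}$ in $\nu$. Then $2\av{(e^{i\s}\cdot\nu)^2}\ge\nu_2^2$, and the last factor in \eqref{gain} is at least
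\[
\frac{4n^2}{r^2}+(8\ka^2-f^2)(1-\nu_2^2)-C\sup_\s|\psi|>0.
\]
So, without changing $V_o$, we may also assume $a\ge\varrho_e$. By parity $|\av{N(V)}|\le C\sup_\s|V|^2\,\|V_e\|$. This gives the equation for $a$. As $a(0)\ne0$, it follows that $a>0$.

\smallskip
\noindent\emph{Step 2: the remaining modes.} We have
\begin{equation}\label{N2}
N(a+fe^{i\s})=a(a^2+2f^2)+f(f^2+2a^2)e^{i\s}+a^2fe^{-i\s}+af^2e^{2i\s}.
\end{equation}
Apply \eqref{mon} to $V$ and $V-\zeta$, whose squared moduli are at least $f^2-C\sqrt\mu$. Since $q_k\ge n^2/r^2+\ka^2$ for $k\ne0,1$, we obtain
\begin{equation}\label{z2}
\Delta\|\zeta\|\ge\Big(\frac{n^2}{r^2}+f^2-\frac14\Big)\|\zeta\|-af(a+f).
\end{equation}
The quotient $y=\|\zeta\|/f$ is bounded, and it satisfies $(rf^2y')'\ge rf^2(\frac12y-C\sqrt\mu)$. As in the proof of Lemma \ref{Lw}(iii), this gives $y\le C\sqrt\mu$.

In the coordinates $(\tau,\s)$, equation \eqref{V} is uniformly elliptic with uniformly smooth coefficients, and all derivatives of $V$ are bounded. By \eqref{N2}, the modes $k\ne0,1$ of $N(V)$ have $H^j(d\s)$ norm at most $C_j(\|\zeta\|_{H^j}+af(a+f))$. Differentiating in $\s$ and iterating interior estimates, we get
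\begin{equation}\label{z3}
|\zeta|+|\zeta_\tau|+|\zeta_\s|+|\zeta_{\s\s}|\le C\sup_{|\tau'-\tau|\le1}\big(\|\zeta\|+af(a+f)\big).
\end{equation}
Harnack's inequality for $f$ now gives \eqref{z}. Since $Y_1$ is even, $\partial_\s Y_1=-\frac12(a+f)\sin\frac\s2+O(\sqrt\mu f\s)<0$.
\end{proof}

\subsection{Uniqueness of the zero}

\begin{proposition}\label{III}
For $\ka<\ka_n$ close to $1$, the minimizer of Lemma \ref{dom} has a single zero, which is nondegenerate.
\end{proposition}

\begin{proof}
By Lemma \ref{dom}, $Y_1>0$ for $|\s|<\pi$. So the zeros of $V$ are those of $Y_2(\cdot,\pi)$, and it suffices to show that $\partial_rY_2>0$ at each of them. Take any sequence of zeros $(r_0,\pi)$ with $\ka\to1$.

\smallskip
\noindent\emph{Step 1: blow-up.} Let
\[
M=f(r_0),\qquad\ell^{-2}=\mu+n^{-2/3}+|\beta(r_0)|,\qquad r=r_0+\ell\xi.
\]
Since $M\le\sup|\psi|\le C\sqrt\mu$, the lower bound for $f$ gives $r_0\le(1+o(1))n$. Considering separately $r_0\le n/2$ and $r_0\ge n/2$, we see that $r_0/\ell\to\infty$ and that $\ell^3\beta'(r_0)$ is bounded. So we may assume
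\[
\ell M\to b\ge0,\qquad\ell^2\mu\to\bar\mu,\qquad\ell^2\beta\to\bar\beta(\xi),
\]
with $\bar\beta$ affine and nonincreasing. If $\bar\beta\equiv0$, then $\ell^2n^{-2/3}\to0$, and so $\bar\mu=1$.

The following estimates hold on bounded sets of $\xi$. The Keller-Osserman bound applied to \eqref{af} gives $f\le C/\ell$, hence $|V|\le C/\ell$. By \eqref{z}, $a(r_0)/M\to1$. By Harnack's inequality, $(a,f)/M$ converges in $C^1$ to a pair of positive functions $(\bar a,\bar f)$ with $\bar a(0)=\bar f(0)=1$. Moreover,
\begin{equation}\label{z4}
|\zeta_r|+\delta(|\zeta|+|\zeta_\s|)=o(M/\ell).
\end{equation}
If $\ell$ is bounded, this follows from \eqref{z} because $\delta\le C/\ell$. If $\ell\to\infty$, then $\delta\to\sqrt2$, and \eqref{z2} gives $\Delta\|\zeta\|\ge\frac12\|\zeta\|-CM\ell^{-2}$ on intervals of length of order $\ell$. Thus $\|\zeta\|\le CM\ell^{-2}$, and \eqref{z3} gives \eqref{z4}.

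By \eqref{N2}, $(\bar a,\bar f)$ solves the Euler-Lagrange system of
\[
J(a,f)=\int\Big(a'^2+f'^2-\bar\mu(a^2+f^2)+\bar\beta f^2+\frac{b^2}2(a^4+4a^2f^2+f^4)\Big)d\xi.
\]
In particular $v=\bar f-\bar a$ satisfies
\begin{equation}\label{v}
v''=\big(b^2(\bar a^2-\bar a\bar f+\bar f^2)-\bar\mu\big)v+\bar\beta\bar f,\qquad v(0)=0.
\end{equation}
As $\partial_rY_2(r_0,\pi)=(v'(0)+o(1))M/\ell$, we must show that $v'(0)>0$.

\smallskip
\noindent\emph{Step 2: a competitor.} Suppose first that $\beta(r_0)\ge0$. Let $(\hat a,\hat f)$ equal $(\max(\bar a,\bar f),\min(\bar a,\bar f))$ for $\xi<0$, and $(\bar a,\bar f)$ for $\xi\ge0$. We claim that this pair minimizes $J$ under compactly supported perturbations.

Measure $\E$ in units of $r_0M^2/\ell$, and modify $V$ in three stages. First multiply $Y_2$ by $\min(1,|\xi|/h)$, with $h>0$ small. By \eqref{z4} and $v(0)=0$, this costs $O(h)+o(1)$. Next replace $Y_2$ by $-|Y_2|$ for $r<r_0$, $0<\s<\pi$. There $\beta\ge0$ and $\partial_\s Y_1<0$, so by \eqref{AY} the energy does not increase. The resulting map, divided by $M$, converges locally uniformly to some $a_h+f_he^{i\s}$, and its modes $k=0,1$ converge weakly in $H^1_{\rm loc}$.

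Finally add $M(\chi_1(\xi)+\chi_2(\xi)e^{i\s})$, with $\chi_j\in C_c^\infty(\R)$ real. The quadratic part of $\E$ is diagonal in the Fourier modes, so the change of energy tends to $J(a_h+\chi_1,f_h+\chi_2)-J(a_h,f_h)$. By minimality of $V$, this is at least $-Ch$. As $h\to0$, $(a_h,f_h)\to(\hat a,\hat f)$ in $H^1_{\rm loc}$, and the claim follows.

\smallskip
\noindent\emph{Step 3: conclusion.} The pair $(\hat a,\hat f)$ solves the same ODE system as $(\bar a,\bar f)$ and agrees with it for $\xi\ge0$. So the two coincide, and $v\le0$ for $\xi\le0$. There $\bar\beta\ge0$. Hopf's lemma applied to \eqref{v} gives $v'(0)>0$, unless $v\equiv0$ for $\xi\le0$.

In that case $\bar\beta\equiv0$, $\bar\mu=1$, and $\bar a=\bar f$ is a positive solution of $\bar a''=(3b^2\bar a^2-1)\bar a$ on $\R$. This forces $b>0$ and $3b^2\bar a^2\equiv1$. The second variation of $J$ in the direction $(\chi,-\chi)$ is then a positive multiple of $\int(\chi'^2-\frac23\chi^2)d\xi$. It takes negative values, contradicting Step 2.

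If $\beta(r_0)\le0$, we instead replace $Y_2$ by $|Y_2|$ for $r>r_0$. The same argument gives $v\ge0$ for $\xi\ge0$, where $\bar\beta\le0$, and again $v'(0)>0$.
\end{proof}

\section{Conclusion of the proofs}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Clearly (c) implies (b). If $n\e\ge\ka_n$, then $n\ge2/(5\e)$ by \eqref{kn}. So for small $\e$, Proposition \ref{non} shows that (b) implies (a).

Suppose that (a) holds and (c) fails along a sequence with $\e\to0$. We may assume $n\e\to\bar\ka\in[0,1]$. This contradicts Proposition \ref{I} if $\bar\ka=0$, Proposition \ref{II} if $0<\bar\ka<1$, and Proposition \ref{III} if $\bar\ka=1$.

Theorem \ref{T2} follows in the same way from Propositions \ref{I} and \ref{II}, since $R_*\to1$ when $0<\bar\ka<1$.
\end{proof}

\appendix
\section{The vortex of degree $n$ and the threshold}

We recall from \cite{CEQ,HH} that $0<w<1$, that $w'>0$, and that $w/r^n$ extends to a smooth, even, positive function. At infinity, $1-w^2=n^2r^{-2}+O(r^{-4})$ and $w'=O(r^{-3})$.

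\begin{lemma}\label{Lw}
\begin{itemize}
\item[(i)] The function $P=rw'/w$ satisfies $0<P<n$, and $P\ge\sqrt{n^2-r^2}$ for $r<n$.
\item[(ii)] As $n\to\infty$, $w(nx)^2\to(1-x^{-2})_+$. For $x<1$ the convergence is exponentially fast.
\item[(iii)] Let $\lambda>0$, and let $g\ge0$ be locally Lipschitz. If $g/w$ is bounded and $\Delta g\ge(n^2/r^2+g^2-\lambda^2)g$, then $g\le\lambda w(\lambda\,\cdot)$. If $g\not\equiv0$ satisfies the reverse inequality, then $g\ge\lambda w(\lambda\,\cdot)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The upper bound follows from $(r^{2n+1}(w/r^n)')'<0$. Since $P(0)=n$ and $rP'>n^2-r^2-P^2$, the function $P$ cannot descend to $\sqrt{n^2-r_0^2}$ on $(0,r_0]$.

(ii) For $x<1$ use (i). For $x>1$, any limit of $w(nx+\cdot)$ is a bounded, nonnegative, monotone solution of $-y''=(1-x^{-2}-y^2)y$, hence a constant. It is not zero, since otherwise $w$ would change sign by Sturm's theorem. The case $x=1$ follows by monotonicity.

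(iii) Let $\tilde w=\lambda w(\lambda\,\cdot)$ and $y=g/\tilde w$. In the first case $(r\tilde w^2y')'\ge r\tilde w^4(y^2-1)y$. So $(y-1)_+$ is a bounded convex function of the variable $\int dr/(r\tilde w^2)$, which ranges over $\R$. It is therefore constant, and the inequality forces it to vanish. In the second case use $(1-y)_+$.
\end{proof}

\begin{proof}[Proof of \eqref{kn}]
The number $1-\ka_n^2$ lies between the bottoms of the spectra of $-\Delta+w^2$ and $-\Delta+2w^2$ in $\R^2$. Both are positive. By Lemma \ref{Lw}(ii), the increasing function $n^2w(nx)^2$ tends to $0$ for $x<1$ and to $\infty$ for $x>1$. So both, multiplied by $n^2$, tend to the first Dirichlet eigenvalue $j_0^2$ of the unit disc.

For the lower bound we multiply a translation mode by a power of $r$. This device comes from the known proofs of the instability of $W_n$; see \cite{M95,OS}, and \cite{dPLMWY} for recent index computations. Differentiating the equation of $W_n$ shows that $A_\pm=w'\pm nw/r$ satisfy
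\[
-\Delta A_\pm+\frac{(n\mp1)^2}{r^2}A_\pm+(2w^2-1)A_\pm+w^2A_\mp=0.
\]
Let $g=w/r^n$ and $(a,b)=r^{1-n}(A_+,A_-)=(2ng+rg',rg')$. Set $K=\int g'^2$, $M=\int g^2$ and $M'=\int w^2g^2$. Test the two equations with $r^{2-2n}A_\pm$, keeping the boundary term at $0$. This gives
\[
B(a,b)=-(n-1)a(0)^2+4n(n-1)\int\frac{b^2}{r^2}=-4n(n-1)\big(ng(0)^2-K\big).
\]
Next multiply $g''+\frac{2n+1}rg'+(1-w^2)g=0$ by $rg$ and by $r^2g'$, and integrate in $dr$. We find
\[
ng(0)^2+K=M-M',\qquad 2nK+\frac{n+1}2M'=M.
\]
Hence $ng(0)^2-K=\frac{n-1}{n+1}(M+2K)$. Since $0<-rg'<ng$, we have $\int r^2g'^2\le nM$, and so
\[
\int(a^2+b^2)=4n(n-1)M+2\int r^2g'^2\le2n(2n-1)M.
\]
Therefore
\[
\ka_n^2>\frac{2(n-1)^2}{(n+1)(2n-1)}>\frac{n^2}{(n+3)^2}.
\]
The last inequality amounts to $7n^3-3n^2-24n+18>0$, which holds for $n\ge2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS} A. Aftalion, P. Gravejat, and E. Sandier. Bifurcating solitonic vortices in a strip. arXiv:2411.16482.

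\bibitem{AS} A. Aftalion and E. Sandier. Solitons and solitonic vortices in a strip. arXiv:2205.06031.

\bibitem{BCP} P. Bauman, N. Carlson, and D. Phillips. On the zeros of solutions to Ginzburg-Landau type systems. \emph{SIAM J. Math. Anal.}, 24:1283--1293, 1993.

\bibitem{BBH} F. Bethuel, H. Brezis, and F. H\'elein. \emph{Ginzburg-Landau vortices}. Birkh\"auser, 1994.

\bibitem{BMR} H. Brezis, F. Merle, and T. Rivi\`ere. Quantization effects for $-\Delta u=u(1-|u|^2)$ in $\R^2$. \emph{Arch. Rational Mech. Anal.}, 126:35--58, 1994.

\bibitem{CLWY} H.-G. Chen, Y. Liu, J. Wei, and W. Yang. On Brezis' open problem 2.4. arXiv:2610.34979.

\bibitem{CEQ} X. Chen, C. M. Elliott, and T. Qi. Shooting method for vortex solutions of a complex-valued Ginzburg-Landau equation. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 124:1075--1088, 1994.

\bibitem{Ch} D. Chiron. Vortex helices for the Gross-Pitaevskii equation. \emph{J. Math. Pures Appl.}, 84:1555--1647, 2005.

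\bibitem{CJ} A. Contreras and R. L. Jerrard. Nearly parallel vortex filaments in the 3D Ginzburg-Landau equations. \emph{Geom. Funct. Anal.}, 27:1161--1230, 2017.

\bibitem{CHS} E. Conway, D. Hoff, and J. Smoller. Large time behavior of solutions of systems of nonlinear reaction-diffusion equations. \emph{SIAM J. Appl. Math.}, 35:1--16, 1978.

\bibitem{DDMR} J. D\'avila, M. del Pino, M. Medina, and R. Rodiac. Interacting helical vortex filaments in the three-dimensional Ginzburg-Landau equation. \emph{J. Eur. Math. Soc.}, 24:4143--4199, 2022. arXiv:1901.02807.

\bibitem{DDMR2} J. D\'avila, M. del Pino, M. Medina, and R. Rodiac. Interacting helical traveling waves for the Gross-Pitaevskii equation. arXiv:2103.10718.

\bibitem{dPK} M. del Pino and M. Kowalczyk. Renormalized energy of interacting Ginzburg-Landau vortex filaments. \emph{J. Lond. Math. Soc. (2)}, 77:647--665, 2008.

\bibitem{dPLMWY} M. del Pino, Y. Liu, M. Musso, J. Wei, and W. Yang. Nondegeneracy and Morse index of Ginzburg-Landau vortices. arXiv:2608.04976.

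\bibitem{DGY} L. Duan, Q. Gao, and J. Yang. The helical vortex filaments of Ginzburg-Landau system in $\R^3$. arXiv:2207.11927.

\bibitem{HH} R.-M. Herv\'e and M. Herv\'e. \'Etude qualitative des solutions r\'eelles d'une \'equation diff\'erentielle li\'ee \`a l'\'equation de Ginzburg-Landau. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 11:427--440, 1994.

\bibitem{J} R. L. Jerrard. Lower bounds for generalized Ginzburg-Landau functionals. \emph{SIAM J. Math. Anal.}, 30:721--746, 1999.

\bibitem{M95} P. Mironescu. On the stability of radial solutions of the Ginzburg-Landau equation. \emph{J. Funct. Anal.}, 130:334--344, 1995.

\bibitem{M96} P. Mironescu. Les minimiseurs locaux pour l'\'equation de Ginzburg-Landau sont \`a sym\'etrie radiale. \emph{C. R. Acad. Sci. Paris S\'er. I Math.}, 323:593--598, 1996.

\bibitem{OS} Yu. N. Ovchinnikov and I. M. Sigal. Ginzburg-Landau equation I. Static vortices. In \emph{Partial differential equations and their applications}, CRM Proc. Lecture Notes 12, pages 199--220. Amer. Math. Soc., 1997.

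\bibitem{San} E. Sandier. Locally minimising solutions of $-\Delta u=u(1-|u|^2)$ in $\R^2$. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 128:349--358, 1998.

\bibitem{Sha} I. Shafrir. Remarks on solutions of $-\Delta u=(1-|u|^2)u$ in $\R^2$. \emph{C. R. Acad. Sci. Paris S\'er. I Math.}, 318:327--331, 1994.

\end{thebibliography}

\end{document}
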